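\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=magenta,citecolor=blue,linktocpage]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\del}{\partial}
\newcommand{\n}{\nabla}
\newcommand{\ti}{\tilde}
\newcommand{\ep}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\Ga}{\Gamma}
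\newcommand{\ip}[2]{\left\langle #1,#2\right\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{Bernoulli flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Bernoulli free boundary problem; Flucher--Rumpf conjecture; Constrained flow}

\begin{abstract}
We prove that the interior Bernoulli problem in a bounded convex domain of any dimension has exactly two convex solutions whenever the prescribed gradient exceeds the Bernoulli constant. This settles the conjecture of Flucher and Rumpf for convex solutions. All of these solutions lie on one trajectory of a nonlocal flow with a global term.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Om\subset\bbR^{n+1}$, $n\geq1$, be a bounded convex domain and let $\la>0$. The interior Bernoulli problem asks for a compact set $K\subset\Om$ whose capacitary potential,
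\begin{equation}\label{potential}
\Delta u=0\ \text{ in }\Om\setminus K,\qquad u=0\ \text{ on }K,\qquad u=1\ \text{ on }\del\Om,
\end{equation}
satisfies
\begin{equation}\label{bernoulli}
|Du|=\la\quad\text{on }\del K.
\end{equation}
We call $K$ a \emph{convex solution} with constant $\la$ if, in addition, it is a convex body with smooth boundary. The following results are known.
\begin{enumerate}[(i)]
\item There is a number $\la_\Om>0$, the Bernoulli constant, such that a convex solution exists if and only if $\la\geq\la_\Om$; see Henrot and Shahgholian \cite{HS}.
\item For $\la=\la_\Om$ the convex solution is unique; see Cardaliaguet and Tahraoui \cite{CT}.
\item Nondegenerate solutions, including unstable ones, can be continued locally in $\la$; see Henrot and Onodera \cite{HO}.
\end{enumerate}
In a ball there are two radial solutions for each $\la>\la_\Om$. Flucher and Rumpf \cite{FR} conjectured that the solution set of every convex domain has the same structure; see also \cite{CT,HO}. To our knowledge, neither the existence of a second convex solution for all $\la>\la_\Om$ nor an upper bound for the number of convex solutions was known for general convex domains. In this paper we prove both.

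Our use of a global term follows, and our pinching estimate resembles, the scheme which Bryan, Ivaki and Scheuer \cite{BIS} devised for the Christoffel--Minkowski problem. There, the constant in the equation is released and replaced by a global term that controls a quermassintegral. The convexity of the data is then turned into a pinching estimate by the tensor maximum principle, and this estimate does the work of a constant rank theorem. Our quermassintegral is the volume. Unlike the flow in \cite{BIS}, ours is not parabolic: it moves within the set of solutions.

For a function $\phi$ on $\del K$, let $\hat\phi$ be its harmonic extension to $\Om\setminus K$ with zero values on $\del\Om$, and set
\begin{equation}\label{J}
J\phi=-\del_\nu\hat\phi-H\phi.
\end{equation}
Here $\nu$ is the outward normal of $K$ and $H$ is the sum of the principal curvatures. Our main result reads as follows.

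\begin{thm}[Bernoulli flow]\label{main}
Let $\Om\subset\bbR^{n+1}$ be a bounded convex domain. For every $v\in(0,|\Om|)$ there is exactly one pair $(K_v,\la(v))$ such that $K_v$ is a convex solution with constant $\la(v)$ and volume $v$. The hypersurfaces $\del K_v$ are strictly convex and satisfy the constrained flow
\begin{equation}\label{flow}
\del_vx=\phi\nu,\qquad J\phi=\mu(v),\qquad\int_{\del K_v}\phi=1,
\end{equation}
with the global term $\mu=(\log\la)'$. There is $v_*\in(0,|\Om|)$ such that
\[
\mu<0\ \text{ on }(0,v_*),\qquad\mu>0\ \text{ on }(v_*,|\Om|),
\]
and $\la(v)\to\infty$ as $v\to0$ and as $v\to|\Om|$.
\end{thm}

No smoothness or strict convexity of $\Om$ is assumed. Clearly $\la_\Om=\la(v_*)$, and we obtain the conjectured count.

\begin{cor}\label{count}
The interior Bernoulli problem in a bounded convex domain has no convex solution for $\la<\la_\Om$, exactly one for $\la=\la_\Om$, and exactly two for $\la>\la_\Om$. In the last case $J$ is positive definite on the solution of larger volume. On the other solution $J$ is invertible and has exactly one negative eigenvalue.
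\end{cor}

As in \cite{HS,CT}, these statements concern convex solutions. In a smooth convex planar domain every solution bounded by a Jordan curve is convex, see Remark~\ref{plane}, so there we count all such solutions. We do not exclude disconnected solutions, or nonconvex ones if $n\geq2$.

\subsection*{The Bernoulli problem}
Equation \eqref{bernoulli} says that $K$ is a critical point of the capacity $\int_\Om|Du|^2$ under a volume constraint. It arises in optimal insulation, electrostatics and the theory of ideal fluids; see \cite{FR}. If $\Om$ is the unit ball, the concentric ball of radius $\rho$ is a solution with
\[
\frac1\la=\rho^n\int_\rho^1r^{-n}\,dr.
\]
As $\la$ increases, the larger solution grows and the smaller one shrinks. In the terminology going back to Beurling \cite{Be}, they are elliptic and hyperbolic, respectively. Elliptic solutions can be found by Perron's method. Hyperbolic solutions are unstable, and the comparison principle does not prevent them from bifurcating.

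To rule out bifurcation we have to control the second eigenvalue of $J$. Here the operator of the Christoffel--Minkowski problem enters. The Legendre transform $U$ of a harmonic function satisfies $\si_n(D^2U)=0$, where $\si_n$ is the $n$-th elementary symmetric polynomial of the eigenvalues. In the new variables the eigenvalue bound is an inequality of Alexandrov--Fenchel type for $U$. Such inequalities are classical for convex functions \cite{Sch}, and Guan, Ma, Trudinger and Zhu \cite{GMTZ} proved versions for $k$-convex functions on the sphere under a positivity assumption. Our function $U$ is neither convex nor positive, and it satisfies a boundary condition. We prove the inequality by extending $U$ to one more variable as an envelope of paraboloids.

\subsection*{Constrained flows}
Flows with a global term go back to Gage and Huisken; we refer to \cite{BIS} for an overview. The combination of a global term with a pinching estimate has since been used in the sphere \cite{CS,LWZ}. A nonlocal flow through solutions of the Bernoulli problem was introduced in \cite{HO}. It is parametrized by $\la$, and so it stops at degenerate solutions. The flow \eqref{flow} passes through them. Our final counting argument, which shows that every degenerate solution is an extremal turning point, is in the spirit of the work of Meeks and White \cite{MW} on minimal annuli.

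\subsection*{Outline}
Section~\ref{prelim} fixes the notation and states the results that we quote. Section~\ref{pinching} contains the pinching estimate. In Section~\ref{sec:AF} we prove the inequality of Alexandrov--Fenchel type, and in Section~\ref{sec:stab} we deduce that convex solutions are strictly stable under the volume constraint. The curvature estimates of Section~\ref{sec:est} give long time existence in Section~\ref{sec:LTE}. In Section~\ref{sec:end} we determine the sign of the global term and finish the proof.

\section{Basic conventions and evolution equations}\label{prelim}

We write $D$ for the Euclidean derivative. On a hypersurface, $g$, $\n$, $h$ and $A$ are the induced metric, its connection, the second fundamental form and the Weingarten map, and semi-colons denote covariant derivatives. The principal curvatures $\ka_1\leq\dots\leq\ka_n$ are positive on spheres. Strictly convex means $\ka_1>0$.

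We use two classical results on the potential $u$ of a convex body $K\subset\Om$.
\begin{enumerate}[(A)]
\item\label{lewis} In $\Om\setminus K$ we have $Du\neq0$, and the level sets $M_t=\{u=t\}$, $0<t<1$, are strictly convex; see Lewis \cite{Le}.
\item\label{reg} Lipschitz free boundaries of \eqref{potential}, \eqref{bernoulli} are smooth, with estimates; see Caffarelli \cite{Ca} and Kinderlehrer and Nirenberg \cite{KN}. Thus if a convex solution $K$ contains a ball of radius $1/C$, and $\diam\Om$, $\la$, $1/\la$ and $1/\dist(K,\del\Om)$ are at most $C$, then $\del K$, and $u$ in a one-sided neighborhood of fixed size, satisfy $C^k$-estimates depending only on $n$, $k$ and $C$.
\end{enumerate}

Let $K$ be a convex solution and $M_0=\del K$. The level sets move by $\del_tx=\tau\nu$ with $\tau=|Du|^{-1}$.

\begin{lemma}\label{evol}
For $0\leq t<1$ we have
\[
\del_t\tau=H\tau^2,\qquad\del_tg_{ij}=2\tau h_{ij},\qquad\del_th_{ij}=-\tau_{;ij}+\tau h_i^kh_{kj}.
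\]
In particular $|Du|\leq\la$ and $\dist(K,\del\Om)\geq1/\la$.
\end{lemma}

\begin{proof}
The first equation is $0=\Delta u=D^2u(\nu,\nu)+H|Du|$, and the others are the usual variation formulas. Since $H\geq0$, we get $\tau\geq1/\la$.
\end{proof}

Let $s(z,t)$, $z\in\bbS^n$, be the support functions of any smooth family of strictly convex hypersurfaces with $s_t>0$. Put $r=\bar\n^2s+s\bar g$, where bars refer to the round metric. The function $u$ which equals $t$ on the $t$-th hypersurface satisfies
\begin{equation}\label{support}
\begin{gathered}
Du=\frac z{s_t},\qquad\Delta u=-\frac{F(s)}{s_t^3},\\
F(s)=s_{tt}-s_t^2\tr r^{-1}-r^{-1}(\bar\n s_t,\bar\n s_t);
\end{gathered}
\end{equation}
cf.\ \cite{LS}. The last two terms of $F$ are concave in $s$. This is the concavity behind Borell's inequality \cite{Bo}.

The eigenvalues of a symmetric matrix $Y$ are denoted by $\ga_1\leq\ga_2\leq\cdots$. The G\aa rding cone
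\[
\Ga_k=\{Y:\si_k(Y+tI)>0\text{ for all }t\geq0\}
\]
is convex and stable under addition of nonnegative matrices, and the matrix $\si_k'(Y)$ is positive definite on it. For $k\geq2$ and $Y\in\Ga_k$, the quadratic form $\si_k''(Y)$ is nondegenerate with exactly one positive eigenvalue; see \cite{Ga}. For a smooth function $f$, the Newton tensor $\si_k'(D^2f)$ is divergence free.

For matrices of size $m$ we note two more facts. First, $\ga_1+\ga_2\geq0$ on $\bar\Ga_{m-1}$. Second, since $\si_{m-1}(Y)=\det Y\tr Y^{-1}$,
\begin{equation}\label{cone}
\ga_1<0<\ga_2\ \text{ and }\ \tr Y^{-1}<0\quad\Longrightarrow\quad Y\in\Ga_{m-1}.
\end{equation}

\section{Pinching estimate}\label{pinching}

The convexity of $\Om$ makes the interior level sets strictly convex. We carry this information to the free boundary.

\begin{prop}\label{pinch}
Let $K$ be a convex solution, $0<\delta<1$ and $b=\max_{0\leq t\leq\delta}\max_{M_t}\tau H$. Then on $\del K$ we have
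\[
\ka_1\geq c:=e^{-3b\delta}\min_{M_\delta}\ka_1>0,\qquad h_{ij}\geq\frac c{b\la}Hg_{ij}.
\]
\end{prop}

\begin{proof}
The second inequality follows from the first, because $H\leq b\la$ on $\del K$. Suppose that $\ka_1-ce^{3bt}$ has a negative minimum over $\bigcup_{t\leq\delta}M_t$. It is attained at a point $x_0\in M_{t_0}$ with $t_0<\delta$. Choose principal directions $e_1,\dots,e_n$ at $x_0$ and write $\ka=\ka_1(x_0)\geq0$.

As in Andrews' tensor maximum principle \cite{An}, we gain a term by rotating the eigenvector. Extend $e_1$ to a unit vector field $E$ on $M_{t_0}$ such that, at $x_0$,
\[
\n_1E=0,\qquad\n_jE=\frac{\tau_{;1}}\tau e_j\quad(j\geq2).
\]
The function $h(E,E)$ has a minimum at $x_0$. Hence $\n h_{11}=0$, and the Codazzi equations give
\[
0\leq\tau^2\Delta\big(h(E,E)\big)=\tau^2\Delta h_{11}+4\tau\tau_{;1}H_{;1}+2\tau_{;1}^2(H-n\ka).
\]
With Simons' identity $H_{;11}=\Delta h_{11}-H\ka^2+|A|^2\ka$ we obtain
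\begin{equation}\label{pinch1}
(H\tau^2)_{;11}\geq-H\tau^2\ka^2+2n\ka\tau_{;1}^2+2H\tau\tau_{;11}.
\end{equation}

Along the normal trajectory through $x_0$, extend $e_1$ to a unit vector $e$ by $\del_te=-\tau Ae$, and put $\chi(t)=h(e,e)\geq\ka_1$. By Lemma~\ref{evol},
\begin{equation}\label{pinch2}
\dot\chi=-\n^2\tau(e,e)-\tau|Ae|^2.
\end{equation}
The function $\chi-ce^{3bt}$ has a minimum at $t_0$. If $t_0=0$, then $\dot\chi\geq3bc>0$. This contradicts \eqref{pinch2}, since $\tau$ is constant on $M_0$.

Let $t_0>0$. The Christoffel symbols evolve by
\[
\del_t\Ga_{ij}^k=\tau\n^kh_{ij}+\tau_{;i}h_j^k+\tau_{;j}h_i^k-h_{ij}\n^k\tau.
\]
We differentiate \eqref{pinch2} at $t_0$, and then use \eqref{pinch1} and $\tau_{;11}=-\dot\chi-\tau\ka^2$:
\begin{align*}
\ddot\chi&=-(H\tau^2)_{;11}+2\ka\tau_{;1}^2-\ka|\n\tau|^2+2\tau\ka\tau_{;11}-H\tau^2\ka^2-2\tau\ka\dot\chi\\
&\leq2\tau(H-2\ka)\dot\chi+2\tau^2(H-\ka)\ka^2\\
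&\leq2b|\dot\chi|+2b^2\chi.
\end{align*}
With $c_0=ce^{3bt_0}$ we have $\chi<c_0$, $\dot\chi=3bc_0$ and $\ddot\chi\geq9b^2c_0$. This is a contradiction.
\end{proof}

\begin{rem}\label{smooth-s}
It follows that the support function $s(z,t)$ of $M_t$ is smooth on $\bbS^n\times[0,1)$. By \eqref{support} it satisfies $F(s)=0$, $s_{tt}>0$ and $s_t(\cdot,0)=1/\la$.
\end{rem}

\section{An inequality of Alexandrov--Fenchel type}\label{sec:AF}

Let $B\subset\bbR^{n+1}$ and $\ti B\subset\bbR^{n+2}$ be the unit balls. We write points of $\bbR^{n+2}$ as $P=(p,y)$ and identify $p$ with $(p,0)$. A function $f$ on $B$ or $\ti B$ is a \emph{Robin function} if $\del_\nu f=f$ on the boundary. Examples are the linear functions and
\[
\om(P)=\tfrac12(1+|P|^2).
\]
Tangential differentiation of the boundary condition shows that $\nu$ is an eigenvector of the Hessian of a smooth Robin function.

We call a function $U$ on $\bbR^{n+1}$ with Lipschitz gradient \emph{admissible} if
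\begin{enumerate}[(a)]
\item $D^2U\in\bar\Ga_n$ almost everywhere;
\item $U$ is constant near the origin, and $U|_{\bar B}$ is smooth near $\bbS^n$;
\item $U\leq s_L$, with equality outside $B$, where $s_L$ is the $1$-homogeneous support function of a smooth strictly convex body with the origin in its interior.
\end{enumerate}
Then $U$ is a Robin function. With $T=\si_n'(D^2U)$ we define on $H^1(B)$
\[
Q_U(\psi)=\int_BT(D\psi,D\psi)-\int_{\bbS^n}T(\nu,\nu)\psi^2,
\]
and we use the same symbol for the bilinear form. For $f=U$, and for smooth Robin functions $f$, integration by parts gives
\begin{equation}\label{parts}
Q_U(f,\psi)=-\int_B\psi\,T^{ij}f_{ij}.
\end{equation}
In particular $Q_U(\om)=-\int_B\om\tr T<0$, because $T\geq0$ and $T(\nu,\nu)>0$ on $\bbS^n$. The divergence theorem also gives
\begin{equation}\label{bulk}
Q_U(\psi)=\int_B\big(T(D\psi,D\psi)-2\psi T(D\psi,p)-\psi^2\tr T\big).
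\end{equation}
Minors of the Hessian are weakly continuous. Hence $Q_{U_j}(\psi)\to Q_U(\psi)$ whenever $U_j\to U$ in $C^1(\bar B)$ with uniformly bounded Hessians.

To obtain a strict inequality we use the following local condition on a ball $B_\rho(p_0)\subset B$:
\begin{equation}\label{local}
\begin{gathered}
|DU|\leq C_0\ \text{ on }\bbR^{n+1},\qquad|D^2U|\leq C_0\ \text{ on }B_\rho(p_0),\\
\text{and, if }n\geq2,\quad(\ga_1+\ga_2)(D^2U)\geq1/C_0\ \text{ on }B_\rho(p_0).
\end{gathered}
\end{equation}
Let $[\psi]$ be the distance in $L^2(B_\ep(p_0))$ from $\psi$ to the affine functions.

\begin{prop}\label{AF}
Let $U$ be admissible and satisfy \eqref{local} with $\rho=6\ep$. There is $c=c(n,\ep,C_0)>0$ such that, for all $\psi\in H^1(B)$,
\[
Q_U(\psi,\om)=0\quad\Longrightarrow\quad Q_U(\psi)\geq c[\psi]^2.
\]
\end{prop}

The proof follows the pattern of the Hodge index theorem, cf.\ \cite{Gr}: a linear equation in one more variable reduces the claim to a pointwise inequality. Let $\cC$ be the closed convex cone of symmetric matrices of size $n+2$ whose restriction, as a quadratic form, to every hyperplane lies in $\bar\Ga_n$. By Cauchy's interlacing theorem, $Y\in\cC$ if and only if $\operatorname{diag}(\ga_1,\dots,\ga_{n+1})\in\bar\Ga_n$. The cone $\cC$ is larger than $\bar\Ga_{n+1}$, but G\aa rding's inequality persists on it.

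\begin{lemma}\label{algebra}
Let $Y\in\cC$ with $\ga_2>0$. Then $\ti T=\si_n'(Y)$ is positive definite, and $\si_{n+1}''(Y)(X,X)<0$ for every symmetric $X\neq0$ with $\ti T^{ij}X_{ij}=0$.
\end{lemma}

\begin{proof}
Let $Y$ be diagonal. Denote by $c_{ij}$ the polynomial $\si_{n-1}$ of the eigenvalues other than $\ga_i,\ga_j$. Then
\[
\si_{n+1}''(X,X)=\sum_{i\neq j}c_{ij}(X_{ii}X_{jj}-X_{ij}^2),\qquad\si_{n+1}''(X,I)=2\ti T^{ij}X_{ij}.
\]
So it suffices to show that $\ti T>0$ and that $\si_{n+1}''$ is nondegenerate with at most one positive eigenvalue. This is known if $Y\in\Ga_{n+1}$. By \eqref{cone} we may therefore assume
\[
\ga_1<0,\qquad\alpha:=\sum_ia_i\geq0,\quad\text{where }a_i=1/\ga_i.
\]
For $i\geq2$, the restriction of $Y$ to $e_i^\perp$ has negative determinant and $\si_n\geq0$. Thus $a_i\geq\alpha$. The numbers $b_i=2a_i-\alpha$ satisfy
\[
b_i>0\quad(i\geq2),\qquad\sum_ib_i=-n\alpha\leq0.
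\]
Hence $b_1+b_i<0$ for $i\geq2$, and $\sum_i1/b_i>0$. It follows that
\[
c_{ij}=\tfrac12|\det Y|\,a_ia_j(b_i+b_j)>0\qquad(i\neq j).
\]
This proves $\ti T>0$, and it leaves only diagonal matrices $X$ to consider.

With $x_i=a_iX_{ii}$, $\xi=\sum x_i$ and $\eta=\sum b_ix_i$ we have
\[
\si_{n+1}''(X,X)=|\det Y|\Big(\xi\eta-\sum_ib_ix_i^2\Big).
\]
This is nonpositive on the hyperplane $\eta=0$, because there
\[
|b_1|x_1^2=\frac1{|b_1|}\Big(\sum_{i\geq2}b_ix_i\Big)^2\leq\frac{\sum_{i\geq2}b_i}{|b_1|}\sum_{i\geq2}b_ix_i^2\leq\sum_{i\geq2}b_ix_i^2.
\]
A vector in the kernel satisfies $\eta+b_i\xi=2b_ix_i$ for all $i$. Summing with the weights $1$ and $1/b_i$ gives
\[
n\eta+\xi\sum b_i=0,\qquad\eta\sum1/b_i+n\xi=0.
\]
The determinant $n^2-\sum b_i\sum1/b_i$ is positive. So $\xi=\eta=0$ and $x=0$.
\end{proof}

Next we extend $U$ to a function with Hessian in $\cC$. The argument is a variant of the convex envelope method of Alvarez, Lasry and Lions \cite{ALL}, with paraboloids in place of planes.

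\begin{lemma}\label{extension}
Let $U$ be smooth and admissible. It has an extension $\ti U$ to $\bbR^{n+2}$ with Lipschitz gradient which is even in $y$, is $1$-homogeneous outside $\ti B$, and satisfies $D^2\ti U\in\cC$ almost everywhere.

If \eqref{local} holds with $\rho=5\ep$, then almost everywhere on $B_{2\ep}(p_0)\times(-\ep,\ep)$ we have $|D^2\ti U|\leq C$ and, if $n\geq2$, $(\ga_1+\ga_2)(D^2\ti U)\geq1/C$, where $C=C(n,\ep,C_0)$.
\end{lemma}

\begin{proof}
Let $\cP$ be the $(n+3)$-dimensional space of polynomials
\[
q(P)=\tfrac R2|P|^2+\ip ap+b.
\]
Call $q\in\cP$ a majorant if $q\geq U$ on $\bbR^{n+1}$, and let $\ti U$ be the infimum of all majorants. By (c), every majorant has $R>0$. Put $R_0=\sup|D^2U|$. The tangent paraboloids of $U$ with $R=R_0$ are majorants, so $\ti U$ extends $U$.

Say that points $p_i\in\bbR^{n+1}$ with weights $\theta_i>0$ \emph{represent} $P$ if $q(P)=\sum\theta_iq(p_i)$ for all $q\in\cP$. Equivalently,
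\begin{equation}\label{represent}
\sum\theta_i=1,\qquad\sum\theta_ip_i=p,\qquad\sum\theta_i|p_i-p|^2=y^2.
\end{equation}
Every $P$ has a representation, and each representation gives
\begin{equation}\label{lower}
\ti U(P)\geq\sum\theta_iU(p_i).
\end{equation}

\emph{Step 1: homogeneity.} For $|P_0|\geq1$, with $P_0=(p',y')$, we claim
\[
\ti U(P_0)=\inf\{\ip a{p'}+\rho|P_0|:L\subset\bar B_\rho(a)\}.
\]
If $L\subset\bar B_\rho(a)$, then $\ip ap+\rho(|P|^2+|P_0|^2)/(2|P_0|)$ is a majorant by (c). Conversely, on the sphere $|P|=|P_0|$ a majorant has the form $\ip ap+\rho|P_0|$, and (c) gives $L\subset\bar B_\rho(a)$. This proves the claim.

\emph{Step 2: contact points.} Fix $P$ with $y\neq0$. The function $\ti U$ is a finite concave function of $(p,|P|^2)$, and this point is interior to its domain. A supporting affine function gives a majorant $q$ with $q(P)=\ti U(P)$. Since $R>0$, the set $Z=\{q=U\}\subset\bbR^{n+1}$ is compact.

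The point $P$ is represented by points of $Z$. Otherwise the separation theorem would give $\ell\in\cP$ which is positive on $Z$ and negative at $P$. Then $q+\delta\ell$ would be a majorant for small $\delta>0$, with a smaller value at $P$.

Fix such a representation by distinct points $p_i\in Z$. There are at least two of them, and
\begin{equation}\label{opening}
R|p_i-p_j|=|DU(p_i)-DU(p_j)|,\qquad D^2U(p_i)\leq RI.
\end{equation}
In particular $R\leq R_0$, so that $\ti U-\frac{R_0}2|P|^2$ is concave.

\emph{Step 3: a lower support function.} Let $\cP_0\subset\cP$ consist of the polynomials that vanish at all $p_i$, and hence at $P$. Then $\dim\cP_0\leq n+1$. For $\ell=\frac{R'}2|P|^2+\ip{a'}p+b'$ we have
\[
|D\ell|^2=2R'\ell+|a'|^2-2R'b'.
\]
Thus $|D\ell(P)|=|D\ell(p_i)|$ for $\ell\in\cP_0$. Also $D\ell(p_i)\in\bbR^{n+1}$. Choose a unit vector $\xi\in\bbR^{n+2}$ orthogonal to all $D\ell(P)$, $\ell\in\cP_0$. Then there are linear maps $O_i\colon\bbR^{n+2}\to\bbR^{n+1}$ which vanish on $\xi$, are isometric on $\xi^\perp$, and satisfy $O_iD\ell(P)=D\ell(p_i)$ for $\ell\in\cP_0$.

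For $e\in\bbR^{n+2}$, the functional
\[
\ell\mapsto\ip{D\ell(P)}e-\sum\theta_i\ip{D\ell(p_i)}{O_ie}
\]
on $\cP$ vanishes on $\cP_0$. So it equals $\sum\beta_i(e)\ell(p_i)$ with linear functions $\beta_i$, and $\sum\beta_i=0$. For small $e$, the points $p_i+O_ie$ with the weights $\theta_i+\beta_i(e)$ represent a point $P(e)$ near $P$. It depends smoothly on $e$ because $y\neq0$, and $P(e)=P+e+O(|e|^2)$ by the choice of $\beta_i$. Define a smooth function $f$ near $P$ by
\[
f(P(e))=q(P(e))+\sum(\theta_i+\beta_i(e))(U-q)(p_i+O_ie).
\]
By \eqref{lower}, $f$ touches $\ti U$ from below at $P$. As $U-q$ and its gradient vanish at $p_i$,
\begin{equation}\label{hess}
D^2f(P)=R\,\xi\otimes\xi+\sum\theta_iO_i^TD^2U(p_i)O_i.
\end{equation}
By \eqref{opening}, $R$ is the largest eigenvalue of this matrix. Its restriction to $\xi^\perp$ lies in the convex cone $\bar\Ga_n$. Hence $D^2f(P)\in\cC$ and $D^2f(P)\geq-R_0I$.

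At points with $y=0$, the tangent paraboloid of $U$ with $R=-R_0$ touches $\ti U$ from below, again by \eqref{lower}. It follows that $\ti U+\frac{R_0}2|P|^2$ is convex, and so $D\ti U$ is Lipschitz. Almost everywhere we have $D^2f(P)\leq D^2\ti U(P)\leq RI$, and therefore $D^2\ti U\in\cC$.

\emph{Step 4: local bounds.} Let $|p-p_0|<2\ep$ and $0<|y|<\ep$. By \eqref{represent}, the points $p_i\in B_{4\ep}(p_0)$ have total weight at least $3/4$. Applying \eqref{opening} to one of them gives $R\leq\max(C_0,2C_0/\ep)$. This bounds $|D^2\ti U|$, as $\ga_1\geq-\ga_2$. Finally, $\ga_1+\ga_2$ is concave and nonnegative on $\bar\Ga_n$. For $n\geq2$, \eqref{hess} thus gives $(\ga_1+\ga_2)(D^2\ti U)\geq3/(4C_0)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{AF}]
\emph{Step 1: smoothing.} By the continuity noted after \eqref{bulk}, and since $Q_U(\om)<0$, we may approximate $U$ in $C^1$ with bounded Hessians, provided $c$ stays fixed.

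First average $\vartheta^{-1}U(\vartheta Op)$ against a smooth probability density which is concentrated on factors $\vartheta\geq1$ near $1$ and rotations $O$ near the identity. The result is smooth and admissible, and it satisfies \eqref{local} with $5\ep$ and $2C_0$. So we may assume that Lemma~\ref{extension} applies.

Next smooth $\ti U$ in the same way away from the origin, and by ordinary convolution near the origin. Join the two functions by a fixed cut-off supported in $\frac12\ti B$. Both converge to $\ti U$ in $C^1$, so the derivatives of the cut-off contribute only $o(1)$ to the Hessian. Absorb this error by adding a small multiple of $\om$, and take the even part in $y$. We may thus assume that $\ti U$ is a smooth even Robin function on the closure of $\ti B$, with $D^2\ti U\in\cC$ and $\ga_2>0$, and that $U$ is its restriction to $B$.

The local bounds of Lemma~\ref{extension} persist on $N=B_\ep(p_0)\times(0,\ep/2)$, with $2C$ in place of $C$. By Lemma~\ref{algebra} and compactness, there is $c_1=c_1(n,\ep,C_0)>0$ such that on $N$
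\begin{equation}\label{definite}
\ti T^{ij}X_{ij}=0\quad\Longrightarrow\quad-\si_{n+1}''(X,X)\geq c_1|X|^2.
\end{equation}
Here and below $\ti T$ and $\si_{n+1}''$ are evaluated at $D^2\ti U$. For $n=1$ they are constant, and no lower bound on $\ga_1+\ga_2$ is needed.

\emph{Step 2: an integral identity.} Let $\ti B_+=\ti B\cap\{y>0\}$. For every smooth Robin function $f$ on $\ti B$ we claim
\begin{equation}\label{identity}
Q_U(f|_B)=-\int_{\ti B_+}y\,\si_{n+1}''(D^2f,D^2f).
\end{equation}
The tensor $S=\frac d{d\delta}\big|_{\delta=0}\si_{n+1}'(D^2\ti U+\delta D^2f)$ is divergence free. Hence
\[
\int_{\ti B_+}y\,S^{ij}f_{ij}=\int_{\del\ti B_+}S(\nu,\,yDf-fDy).
\]
On the hemisphere $\nu$ is an eigenvector of $S$, and the integrand vanishes because $f$ and $y$ are Robin functions. On $B$ the integrand is $fS(Dy,Dy)=fT^{ij}f_{ij}$, with $i,j\leq n+1$. Now \eqref{identity} follows from \eqref{parts}. By density it holds for Robin functions in $W^{2,k}(\ti B)$, $k>n+2$.

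\emph{Step 3: the linear equation.} Let $Q_U(\psi,\om)=0$. By density we may assume that $\psi$ is smooth and, up to a multiple of $\om$, $1$-homogeneous near $\bbS^n$. Then it extends to a smooth Robin function $f_0$ on $\ti B$.

The operator $\cL=\ti T^{ij}\del_i\del_j$ is uniformly elliptic, self-adjoint under the Robin condition, and commutes with $y\mapsto-y$. If $\zeta$ is an odd function in its kernel, then
\[
\int_{\ti B}y^2\,\ti T\big(D(\zeta/y),D(\zeta/y)\big)=0,
\]
so $\zeta$ is a multiple of $y$. Polarizing \eqref{identity}, we find
\[
2\int_{\ti B_+}y\,\cL f_0=-Q_U(\psi,\om)=0.
\]
By the Fredholm alternative there is an odd Robin function $\zeta\in W^{2,k}(\ti B)$ with $\cL\zeta=-\cL f_0$ in $\ti B_+$. The function $f=f_0+\zeta$ extends $\psi$ and solves $\cL f=0$ in $\ti B_+$. From \eqref{identity}, Lemma~\ref{algebra} and \eqref{definite} we obtain
\[
Q_U(\psi)\geq c_1\int_Ny\,|D^2f|^2.
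\]
By the Hardy and Poincar\'e inequalities, this integral controls the squared distance in $H^1(N)$ from $f$ to the affine functions. The trace theorem completes the proof.
\end{proof}

\section{Stability}\label{sec:stab}

The operator $J$ is symmetric, and
\begin{equation}\label{form}
\int_{\del K}\phi J\phi=\int_{\Om\setminus K}|D\hat\phi|^2-\int_{\del K}H\phi^2.
\end{equation}

\begin{prop}\label{stable}
Let $K$ be a convex solution. If $0\neq\phi\in C^{2,\alpha}(\del K)$ and $\int_{\del K}\phi=0$, then $\int_{\del K}\phi J\phi>0$.
\end{prop}

\begin{proof}
After scaling and translating, $\la=1$ and $B_{r_0}(0)\subset K$ for some $r_0>0$.

\emph{Step 1: the Legendre transform.} Extend the support function $s(\cdot,t)$ of $M_t$ to be $1$-homogeneous. Fix $t_0\in(\frac12,1)$ and put
\[
U(p)=\min_{0\leq t\leq t_0}\big(s(p,t)-t\big).
\]
By Remark~\ref{smooth-s} the minimum is attained at a unique $t(p)$, which is a Lipschitz function of $p$, and $DU(p)=Ds(p,t(p))$ for $p\neq0$. We have $t(p)=0$ outside $B$, and $t(p)=t_0$ on
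\[
\cH=\{\rho z:z\in\bbS^n,\ 0\leq\rho<1/s_t(z,t_0)\}.
\]
By \eqref{support}, $Du$ is a diffeomorphism from $G=\bigcup_{t\leq t_0}M_t$ onto $\cR=\bar B\setminus\cH$. We use it to identify functions on $G$ and on $\cR$. Then on $\cR$
\[
t(p)=u,\qquad U=\ip x{Du}-u,\qquad D^2U=(D^2u)^{-1}.
\]
The matrix $D^2u$ is trace free and positive definite on the tangent spaces of $M_t$. So $D^2U$ has exactly one negative eigenvalue and $\tr(D^2U)^{-1}=0$. Hence $\si_n(D^2U)=0$ on $\cR$, and $D^2U\in\bar\Ga_n$ by \eqref{cone} and approximation. If $n\geq2$, then also $\ga_1+\ga_2>0$ there. Outside $\cR$ the function $U$ is locally convex.

Near the origin we replace $s(p,t_0)$ by $\beta(s(p,t_0))$, where $\beta$ is smooth, convex and nondecreasing, constant near $0$, and equal to the identity outside a small interval. Now $U$ is admissible, with $L=K$. Fix a ball $B_{6\ep}(p_0)$ with closure in $Du(\{0<u<\frac12\})$. Then \eqref{local} holds with a constant independent of $t_0$.

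On $\cR$ we have $T=|\det D^2U|\,(D^2U)^{-2}$. On $\bbS^n$ we have $T(\nu,\nu)=\si_{n-1}(r)=H\det r$. So for $\psi\in H^1(B)$ constant on $\cH$, a change of variables gives
\begin{equation}\label{change}
Q_U(\psi)=\int_G|D_x\psi|^2\,dx-\int_{\del K}H\psi^2.
\end{equation}

\emph{Step 2: the volume constraint.} Put $m(p)=U(p)+t(p)$. By \eqref{parts},
\[
Q_U(U,\psi)=-n\int_{\cH}\psi\,\si_n(D^2U).
\]
If $\psi$ vanishes on $\cH$, this and \eqref{change} yield
\begin{equation}\label{constraint}
Q_U(m,\psi)=\int_G\ip{Du}{D_x\psi}=-\int_{\del K}\psi.
\end{equation}
The flux $\int_{M_t}|Du|$ equals $|\del K|$ for all $t$. Hence $\int_G|Du|^2=t_0|\del K|$ and
\[
Q_U(m)=t_0|\del K|-n\int_{\cH}(m+t_0)\,\si_n(D^2U).
\]
Away from the modification near the origin, we have $m(\rho z)=\rho s(z,t_0)$ and $\si_n(D^2U)=\rho^{-n}\det r$ on $\cH$. On the modified part the integrand is nonnegative. Integrating in polar coordinates, we get
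\[
Q_U(m)\leq-(n-1)t_0|\del K|-\frac n2\int_{M_{t_0}}\ip x\nu|Du|^2+o(1)
\]
as the modified part shrinks. By the Cauchy--Schwarz inequality, the last integral is at least $r_0|\del K|^2/|\del\Om|$. So we can arrange $Q_U(m)\leq-c_2$, with $c_2>0$ independent of $t_0$.

Let $\psi$ vanish on $\cH$ and have mean zero on $\del K$. Proposition~\ref{AF} and $Q_U(m)<0$ imply $Q_U(m,\om)\neq0$. Choose $a\in\bbR$ with $Q_U(\psi-am,\om)=0$. By \eqref{constraint},
\[
Q_U(\psi)=Q_U(\psi-am)-a^2Q_U(m)\geq c[\psi-am]^2+c_2a^2\geq c_3[\psi]^2.
\]
The constant $c_3>0$ is independent of $t_0$, because so is $m$ on $B_\ep(p_0)$.

\emph{Step 3: conclusion.} The function $\hat\phi$ is an $H^1$-limit of functions that equal $\phi$ on $\del K$ and vanish near $\del\Om$. Letting $t_0\to1$, we obtain
\[
\int_{\del K}\phi J\phi\geq c_3[\hat\phi]^2.
\]
Suppose $[\hat\phi]=0$. Then $\hat\phi=\ip b{Du}+b_0$ on an open set, and hence on $\Om\setminus K$, since both sides are harmonic. As $\phi$ and $\nu$ have mean zero, $b_0=0$ and $b\neq0$. So $\ip b{Du}\to0$ at $\del\Om$.

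Move a small ball inside $\Om$ in the direction $b$ until it touches $\del\Om$ at a point $x_1$. By convexity, its outer normal at $x_1$ has positive inner product with $b$. Hopf's lemma gives $1-u(x_1-\delta b)\geq c_4\delta$ for small $\delta>0$ and some $c_4>0$. This contradicts $\ip b{Du}\to0$.
\end{proof}

\section{Curvature estimates}\label{sec:est}

The volume controls the constant $\la$, and with it all derivatives of the curvature. We allow the domain to vary.

\begin{lemma}\label{compact}
Let $\Om_j\to\Om$ be bounded convex domains converging in the Hausdorff distance. Let $K_j$ be convex solutions in $\Om_j$ with constants $\la_j$ and $|K_j|\to v\in(0,|\Om|)$. Then a subsequence converges smoothly to a strictly convex solution in $\Om$, and the constants converge as well.
\end{lemma}

\begin{proof}
A subsequence converges to a convex body $K\subset\bar\Om$ of volume $v$. Since $0<v<|\Om|$, the boundary $\del K$ meets $\Om$. Choose $0\leq\zeta\in C_c^\infty(\Om)$ with $\int_{\del K}\zeta>0$. For large $j$,
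\[
\la_j\int_{\del K_j}\zeta=\int_{\Om_j}u_j\Delta\zeta\leq\int_\Om|\Delta\zeta|.
\]
So $\la_j$ is bounded above. By Lemma~\ref{evol}, $\dist(K_j,\del\Om_j)\geq1/\la_j$ and $\la_j\geq1/\diam\Om_j$. Now (\ref{reg}) gives smooth convergence of $\del K_j$, and of $u_j$ near $\del K_j$. The $u_j$ are uniformly Lipschitz, so their limit is the potential of $K$ in $\Om$. Thus $K$ is a convex solution, and it is strictly convex by Proposition~\ref{pinch}.
\end{proof}

\begin{lemma}\label{ends}
Let $K_j$ be convex solutions in $\Om$ with $|K_j|\to0$ or $|K_j|\to|\Om|$. Then $\la_j\to\infty$.
\end{lemma}

\begin{proof}
Suppose a subsequence of $\la_j$ is bounded. Then the $K_j$ stay away from $\del\Om$, which excludes $|K_j|\to|\Om|$. A further subsequence converges to a compact convex set $K\subset\Om$ without interior points. The potentials converge to a Lipschitz function $u$ which vanishes on $K$ and is positive and harmonic in $\Om\setminus K$.

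The set $K$ lies in a closed half-hyperplane whose edge contains a point $x_0\in K$. The complement of this half-hyperplane carries a positive harmonic function with zero boundary values which is homogeneous of degree $\frac12$ about $x_0$. So a slightly smaller smooth cone, whose closure meets $K$ only at $x_0$, carries such a function of some degree less than $1$. By the maximum principle, $u$ dominates a positive multiple of it near $x_0$. This contradicts the Lipschitz bound.
\end{proof}

\section{Long time existence}\label{sec:LTE}

Let $\cB$ be the set of all convex solutions in $\Om$, with arbitrary constants. By Lemma~\ref{compact}, the Hausdorff and the smooth topology agree on $\cB$.

\begin{prop}\label{LTE}
The set $\cB$ is not empty. Each of its components is a smooth curve $(K_v)_{0<v<|\Om|}$ with $|K_v|=v$, which solves \eqref{flow} with $\mu=(\log\la)'$.
\end{prop}

\begin{proof}
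Let $K\in\cB$, and describe nearby bodies by their radial functions $\rho$ about an interior point of $K$. The map
\[
\Phi(\rho)(z)=|Du_\rho|(\rho(z)z)
\]
is smooth from an open subset of $C^{2,\alpha}(\bbS^n)$ to $C^{1,\alpha}(\bbS^n)$. This follows from Schauder theory after pulling \eqref{potential} back by diffeomorphisms which equal the identity away from $\del K$; cf.\ \cite[Ch.~5]{HP}. No regularity of $\del\Om$ is involved.

Under a variation of $K$ with normal speed $\phi$, the variation of $u$ is $-\la\hat\phi$. Since $|Du|$ is constant on $\del K$, the variation of $\Phi$ is
\begin{equation}\label{linear}
-\la\,\del_\nu\hat\phi+\phi\,D^2u(\nu,\nu)=\la J\phi.
\end{equation}
The map $\phi\mapsto\del_\nu\hat\phi$ is an isomorphism from $C^{2,\alpha}$ to $C^{1,\alpha}$, so $J$ is Fredholm of index zero. The same is then true for the linearization
\[
(\phi,\dot\la)\mapsto\Big(\la J\phi-\dot\la,\ \int_{\del K}\phi\Big)
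\]
of the system $\Phi(\rho)=\la$, $|K_\rho|=v$. By Proposition~\ref{stable} it is injective, and hence invertible.

The implicit function theorem shows that the solutions near $K$ form a smooth curve parametrized by $v$. They are convex, because $K$ is strictly convex, and they are smooth by (\ref{reg}). By \eqref{linear} the curve solves \eqref{flow}. Thus the volume is a local homeomorphism from $\cB$ to $(0,|\Om|)$. It is proper by Lemma~\ref{compact}, so it maps every component bijectively onto this interval.

It remains to find one solution. Suppose first that $\del\Om$ is smooth and strictly convex, and let $\Om_\theta=(1-\theta)B+\theta\Om$. Consider the set of $\theta\in[0,1]$ for which $\Om_\theta$ has a convex solution of volume $\frac12|\Om_\theta|$. It contains $0$. It is open by the same application of the implicit function theorem, and closed by Lemma~\ref{compact}. So it contains $1$. For a general $\Om$, approximate by smooth strictly convex domains and apply Lemma~\ref{compact} once more.
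\end{proof}

\section{The global term and completion of the proof}\label{sec:end}

We show that $\mu$ can only vanish at the least value of $\la$. This also recovers the uniqueness theorem of \cite{CT}.

\begin{lemma}\label{turning}
Suppose $\mu=0$ at $K\in\cB$. If $K'\in\cB$ has constant $\la'\leq\la$, then $K'=K$.
\end{lemma}

\begin{proof}
The speed $\phi$ at $K$ satisfies $J\phi=0$ and $\int_{\del K}\phi=1$. Together with Proposition~\ref{stable}, this shows that the form \eqref{form} is nonnegative and that $\phi$ minimizes it. Then $|\hat\phi|$ is a minimizer too, and hence harmonic. The strong maximum principle and Hopf's lemma give $\phi>0$.

Let $s$ and $s'$ be the support functions of the level sets of the two potentials. Put $\eta=s'-s$ and $s^\theta=s+\theta\eta$ for $0\leq\theta\leq1$. The function $\theta\mapsto F(s^\theta)$ is concave and vanishes at both endpoints. Define
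\[
w(x)=\frac\eta{s_t}\big(\nu(x),u(x)\big).
\]
Then $-w$ is the derivative at $\theta=0$ of the function whose level sets are given by $s^\theta$. By \eqref{support},
\begin{equation}\label{sub}
\Delta w=s_t^{-3}\,\frac d{d\theta}\Big|_{\theta=0}F(s^\theta)\geq0\quad\text{in }\Om\setminus K.
\end{equation}
We have $w\to0$ at $\del\Om$, since $\eta\to0$ as $t\to1$ and $1/s_t\leq\la$. On $\del K$ the function $s_t$ is constant and $s_{tt}=Hs_t^2$. Therefore
\[
\del_\nu w+Hw=\la^2\eta_t=\la^2\Big(\frac1{\la'}-\frac1\la\Big)\geq0.
\]
Let $w_0=w|_{\del K}$. The maximum principle gives $w\leq\hat w_0$, so that
\[
-Jw_0=\del_\nu\hat w_0+Hw_0\geq\del_\nu w+Hw\geq0.
\]
On the other hand $\int_{\del K}\phi Jw_0=\int_{\del K}w_0J\phi=0$. Since $\phi>0$, all these inequalities are equalities. Hence $\la'=\la$, $Jw_0=0$, and $w=\hat w_0$ by Hopf's lemma.

Now \eqref{sub} and concavity imply $F(s^\theta)=0$ for all $\theta$. At $t=0$ this says that $\tr(r+\theta(r'-r))^{-1}$ is affine in $\theta$, which forces $r'=r$. So $K'=K+a$ for some vector $a$, and $w_0=\la\ip a\nu$. This function has mean zero and lies in the kernel of $J$. Proposition~\ref{stable} gives $a=0$.
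\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} and Corollary~\ref{count}]
By Proposition~\ref{LTE} and Lemma~\ref{ends}, $\la$ tends to infinity at both ends of every component of $\cB$. So every component contains a zero of $\mu$. By Lemma~\ref{turning}, $\mu$ has at most one zero on all of $\cB$. Hence $\cB$ is a single curve, and $\mu$ changes sign exactly once, from negative to positive. This proves the theorem and the count in the corollary.

Finally, $\int_{\del K_v}\phi J\phi=\mu(v)$. With respect to the form \eqref{form}, $\phi$ is orthogonal to the functions of mean zero, and on those the form is positive definite. So $J$ is positive definite for $v>v_*$. For $v<v_*$ it is invertible with exactly one negative eigenvalue.
\end{proof}

\begin{rem}\label{plane}
Let $\del\Om$ be smooth, and let $K$ be any smooth solution of \eqref{bernoulli} with $\Om\setminus K$ connected. The function $|Du|^2$ is subharmonic and not constant. Its outer normal derivative on $\del\Om$ is $-2H|Du|^2\leq0$. By Hopf's lemma its maximum is attained on $\del K$, and $H>0$ there. For $n=1$ this well-known argument shows that every solution bounded by a Jordan curve is convex.
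\end{rem}

\end{document}
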